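\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\pt}{\mathfrak p}
\newcommand{\pD}{{}^p\!D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}

\title[Twin primes over global function fields]{On the twin primes conjecture over global function fields with more than $10^4$ constants}
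\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood formula for prime pairs, with a power saving uniform in the shift, on every curve over $\F_q$ with $q>10^4$. The characteristic and the genus are arbitrary. The formula was previously known for $\F_q[T]$ when $q$ is a power of an odd prime $p$ with $q>685090p^2$ or $q>10^{200}$. The proof rests on a vanishing theorem for the cohomology attached to two-point correlations of the M\"obius function, and on Betti number bounds derived from an exact Euler characteristic computation.
\end{abstract}

\maketitle

\section{Introduction}

This paper counts twin primes in every global function field whose field of constants has more than $10^4$ elements.

Let $X$ be a smooth projective geometrically connected curve of genus $\gamma$ over a finite field $\F_q$ of characteristic $p$. A \emph{prime} is a closed point of $X$, and we fix one, called $\infty$. The norm of a divisor $E$ is $|E|=q^{\deg E}$. We put
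\[
Z_X(u)=\prod_P\left(1-u^{\deg P}\right)^{-1},\qquad c_X=\lim_{u\to1/q}(1-qu)Z_X(u).
\]
A nonzero section $f$ of a line bundle is \emph{prime} if its divisor is a prime, and $E\mid f$ means $E\le\dv f$.

\subsection{The main result - twin primes on curves}

Let $\cL$ be a line bundle of degree $n$ on $X$, and let $h$ be a nonzero section of $\cL$. Choose $\xi\in\cL|_\infty$ with $\xi\ne0$ and $\xi+h(\infty)\neq0$. The set
\[
\cM=\{f\in H^0(X,\cL): f(\infty)=\xi\}
\]
takes the place of the monic polynomials of degree $n$. For large $n$ it has $q^{n+1-\gamma-\deg\infty}$ elements. The singular series is
\[
\mathfrak S(h)=c_X^{-2}\left(1-|\infty|^{-1}\right)^{-2}\prod_{P\ne\infty}\frac{1-|P|^{-1}-|P|^{-1}\mathbf 1_{P\nmid h}}{(1-|P|^{-1})^{2}}.
\]
For $q>2$ it is bounded away from zero independently of $h$.

\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for every prime power $q>10^4$ and all $X,\infty,\cL,h,\xi$ as above with $n\ge1$,
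\[
\#\{f\in\cM: f\text{ and }f+h\text{ are prime}\}=\mathfrak S(h)\frac{|\cM|}{n^2}+O\left(q^{(1-\delta)n}\right).
\]
The implied constant depends only on $X$ and $\infty$. For odd $q>10^{103}$ one can take $\delta=1/16$.
\end{thm}

With $\cL=\cO(N\infty)$, the theorem counts pairs of prime elements with a given difference in the ring of functions regular away from $\infty$. As $h$ may vary with $\cL$, it is also a Goldbach theorem. On $\PP^1$ we have $c_X=(1-q^{-1})^{-1}$, and we obtain the following.

\begin{cor}\label{poly}
Let $q>10^4$ be a prime power. Uniformly for nonzero $h\in\F_q[T]$ of degree less than $n$, the number of monic $f\in\F_q[T]$ of degree $n$ with $f$ and $f+h$ irreducible is
\[
\frac{q^n}{n^2}\prod_P\frac{1-|P|^{-1}-|P|^{-1}\mathbf 1_{P\nmid h}}{(1-|P|^{-1})^{2}}+O_q\left(q^{(1-\delta)n}\right),
\]
where $P$ runs over the monic irreducibles.
\end{cor}

Among the fields covered are
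\[
\F_{10007},\quad\F_{101^2},\quad\F_{23^3},\quad\F_{11^4},\quad\F_{7^5},\quad\F_{5^6}.
\]

Sawin and Shusterman \cite[Theorem 1.1]{SS} proved the asymptotic of Corollary \ref{poly} for odd $p$ and $q>685090p^2$. The level of distribution entering their proof was later raised by Sawin \cite{Saw} and by Bagshaw \cite{Bag}. Recently Gou, Wang and Xu \cite{GWX} removed the dependence on $p$, obtaining the asymptotic with $\delta=1/24$ for odd $q>10^{200}$. In positive genus we know of no earlier asymptotic with $q$ fixed. There, Bank and Foster \cite{BF} treated the limit $q\to\infty$, following Bary-Soroker \cite{BS}, and Kai \cite{Kai} proved a Maynard--Tao theorem.

We follow the plan of \cite{SS}, which derives twin primes from a uniform two-point Chowla estimate and a level of distribution beyond $1/2$. Our versions of these two inputs are described next.

\subsection{The key ingredient - a uniform Chowla estimate}

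Let $\mu$ be the M\"obius function on effective divisors. We write $E^\sharp$ for the part of $E$ made of the primes that occur with multiplicity at least $2$, taken with their multiplicities. For effective divisors $B,D$ prime to $\infty$, put
\[
\cM_{B,D}=\{f\in\cM: B\mid f,\ D\mid f+h\},\qquad \sigma=\deg B^\sharp+\deg D^\sharp+2\deg\infty .
\]
Set $\kappa=11/2$ if $q$ is odd, and $\kappa=15/2$ if $q$ is even.

\begin{thm}\label{chowla}
Fix a real number $s$ with $q^{-1/2}<s<1/2$. If $\cM_{B,D}$ has $q^d$ elements, then
\begin{multline*}
\sum_{f\in\cM_{B,D}}\mu(\dv f-B)\,\mu(\dv(f+h)-D)\\
\ll q^d\,(1+2s)^{2n-\deg B-\deg D}\,(s\sqrt q)^{-(d-\sigma)/\kappa},
\end{multline*}
with an implied constant depending only on $q,\gamma$ and $s$.
\end{thm}

In \cite{SS} such sums are split according to the derivative of $f$, which forces $q$ to be large compared with $p$. Like Gou, Wang and Xu, we instead show that the cohomology of a discriminant complement with sign coefficients vanishes in a linear range, and we bound the remaining Betti numbers. They obtain the vanishing from a cohomological sieve, and the Betti bounds from general estimates for complete intersections. We argue differently at both steps.

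Along the discriminant the sign sheaf has no local cohomology, and the complement of the discriminant is affine. This would give vanishing at once, were it not for the hyperplane at infinity of $\cM_{B,D}$, where $f$ and $f+h$ have the same zeros and the two signs cancel. We therefore use only small pieces of the discriminant, namely the loci where $f/h$ has a double zero at one of finitely many fixed points of $X$. A blow-up separates such a locus from the corresponding branch of the discriminant of $f+h$. Our local argument can then fail at a fixed point only in the presence of further multiple zeros, and a dimension count shows that it seldom fails at many fixed points simultaneously.

For the Betti numbers we pass to generic linear sections and Euler characteristics, as Katz does in \cite{Kat}. After a deformation to characteristic zero, we compute these Euler characteristics exactly. This is what keeps the bound on $q$ small.

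\subsection{A further ingredient - level of distribution}

For an effective divisor $E$ put
\[
\mu_c(E)=\sum_{C\le E,\ \deg C=c}\mu(C),
\]
and let $\mu_c(f)=\mu_c(\dv f)$. The von Mangoldt function is $\Lambda=-\sum_c c\,\mu_c$. Call a pair $(x,v)$ of positive reals \emph{admissible} if
\begin{equation}\label{adm}
y=\frac{1+x}{1-2xv-xv^2}\quad\text{satisfies}\quad 0<vy<1 .
\end{equation}

\begin{thm}\label{level}
Fix an admissible pair $(x,v)$. Let $M$ be a reduced effective divisor of degree $m$ with $1\le m\le n-2\gamma$, and let $t$ be a nowhere vanishing section of $\cL|_M$. Then for every integer $c$,
\[
\sum_{\substack{f\in H^0(X,\cL)\\ f|_M=t}}\mu_c(f)\ll x^{-c}y^mv^{m-n}\left(q^{(n-m)/2}+q^{n-m-c/2}\right),
\]
with an implied constant depending only on $q,\gamma,x$ and $v$.
\end{thm}

On $\PP^1$, estimates of this strength are due to Sawin \cite{Saw}. We take from that paper the idea of compactifying the family of progressions so that it is locally a product along the boundary.

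\subsection{What remains open}

Theorem \ref{main} should hold for every $q$, and we do not prove this. Our method weighs exponentially large Betti numbers against powers of $\sqrt q$, so it needs a lower bound on $q$, although $10^4$ is not its exact limit. Our error term is also far from square-root cancellation.

\subsection{Notation}

Sheaves are constructible $\Ql$-sheaves with $\ell\neq p$. Geometry is done over $k=\overline{\F}_q$, which we enlarge when a generic choice is made. We write $[u^n]F$ for the coefficient of $u^n$ in $F$. Besides the Grothendieck--Lefschetz formula and Deligne's theory of weights \cite[3.3.1, 3.4.1]{Del}, we use these facts about the perverse $t$-structure.

\begin{itemize}
\item[(P1)] For an affine morphism $\pi$, the functor $R\pi_*$ preserves $\pD^{\le0}$ and $R\pi_!$ preserves $\pD^{\ge0}$.
\item[(P2)] On a local complete intersection of pure dimension $d$, the complex $\Ql[d]$ is perverse.
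\item[(P3)] If an immersion $\iota$ is locally defined by $e$ equations, then $\iota^!$ maps $\pD^{\le a}$ to $\pD^{\le a+e}$.
\item[(P4)] A complex in $\pD^{\le a}$ whose support has dimension at most $e$ has no cohomology in degrees above $a+e$.
\end{itemize}
Over a field, see \cite[4.1, 4.2]{BBD}. By a theorem of Gabber, (P1) and (P2) also hold for schemes of finite type over a complete strictly henselian trait, with dimension meaning total dimension; see \cite[Section 2]{Ill} and \cite[Expos\'e XV]{ILO}.

\section{Betti numbers}

Let $\pi\colon X^n\to X^{(n)}$ be the quotient by $S_n$. For $0\le c\le n$, let $K_c$ be the summand of $\pi_*\Ql$ on which $S_c\times S_{n-c}$ acts through the sign of the first factor. It has weight $0$ and trace function $(-1)^c\mu_c$. In particular $K_n$ is the \emph{sign sheaf}: the sign local system on reduced divisors, extended by zero.

For $1\le\nu\le r$, take a line bundle $\cL_\nu$ of degree $n_\nu>2\gamma$, an integer $0\le c_\nu\le n_\nu$, and an injective linear map $k^{d+1}\to H^0(\cL_\nu)$. These give maps $\PP^d\to X^{(n_\nu)}$. Let $\cK$ be the tensor product of the pullbacks of the $K_{c_\nu}$, let $\A^d\subset\PP^d$ be the complement of a hyperplane, and put
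\[
b_i=\dim H_c^{2d-i}(\A^d,\cK).
\]
The goal of this section is the following bound.

\begin{prop}\label{betti}
We have $b_i=0$ unless $0\le i\le d$. Moreover:
\begin{enumerate}
\item If $r=1$, $(n_1,c_1)=(n,c)$, and $(x,v)$ is admissible, then $b_i\ll_{\gamma,x,v}x^{-c}y^{n-i}v^{-i}$.
\item If $r=2$, $c_\nu=n_\nu$ for both $\nu$, and $0<s<1/2$, then $b_i\ll_{\gamma,s}(1+2s)^{n_1+n_2}s^{-i}$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lef}
The group $H^j_c(\A^d,\cK)$ vanishes for $j<d$. Let $H$ be a generic hyperplane. For $j>d$, the group $H_c^j(\A^d,\cK)$ is a quotient of $H_c^{j-2}(\A^d\cap H,\cK)$. Also,
\[
\dim H_c^d(\A^d,\cK)\le(-1)^d\left(\chi_c(\A^d,\cK)-\chi_c(\A^d\cap H,\cK)\right).
\]
\end{lem}

\begin{proof}
Let $W\to\A^d$ be the pullback of $\prod X^{n_\nu}\to\prod X^{(n_\nu)}$, which is a finite flat map of smooth varieties. Then $W$ is an affine local complete intersection of dimension $d$, and $\cK$ is a summand of the pushforward of its constant sheaf. The first claim follows from (P1) and (P2).

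Let $\cK_!$ be the extension by zero of $\cK$ from $\A^d$ to $\PP^d$. The universal hyperplane is smooth over $\PP^d$, so for generic $H$ relative purity gives, ignoring twists, an exact sequence
\[
H_c^{j-2}(\A^d\cap H,\cK)\to H_c^j(\A^d,\cK)\to H^j(\PP^d\setminus H,\cK_!)\to H_c^{j-1}(\A^d\cap H,\cK).
\]
The third term vanishes for $j>d$ by (P1), and for $j<d$ because its neighbors vanish. For $j=d$ the first term is zero. The remaining claims follow.
\end{proof}

Lift $X$ to the Witt vectors of $k$. For $0\le i\le d$, let $e_i$ be the value of $\chi(\PP^i,\cK)$ on the resulting curve in characteristic zero, for generic line bundles of degrees $n_\nu$ and generic linear maps $k^{i+1}\to H^0(\cL_\nu)$. Put $e_{-1}=e_{-2}=0$ and
\[
\Gamma_i=(-1)^i(e_i-2e_{i-1}+e_{i-2}).
\]

\begin{lem}\label{semi}
For $0\le i\le d$ we have $b_i\le\Gamma_i$.
\end{lem}

\begin{proof}
Applying Lemma \ref{lef} $d-i$ times, we may assume that $d=i$. The choices of line bundles and injective linear maps on the lifted curve form a smooth integral scheme over the Witt vectors. Map a complete strictly henselian trait $S$ to it, sending the closed point $0$ to our data and the generic point $\eta$ to the generic point.

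The varieties $W$ above form an affine flat local complete intersection $\varpi\colon\mathcal W\to S$. By (P1) and (P2), $R\varpi_!\Ql$ lies in $\pD^{\ge i+1}(S)$, so its $i$-th cohomology with support at $0$ vanishes. Since $R^j\varpi_!\Ql=0$ for $j<i$, this says that $H^i_c(\mathcal W_0)\to H_c^i(\mathcal W_{\bar\eta})$ is injective. The map commutes with the symmetric groups, so $\dim H^i_c(\A^i,\cK)$ is at most its generic value in characteristic zero. That value is at most $\Gamma_i$ by Lemma \ref{lef}, because generically $\chi_c(\A^j,\cK)=e_j-e_{j-1}$.
\end{proof}

\begin{lem}\label{euler}
In the two cases of Proposition \ref{betti} we have, respectively,
\begin{align}
\Gamma_i&=[x^cv^i]\ \frac{(1+x)^{n-i}(1+xv^2)^\gamma(1-xv)^{4-4\gamma}}{(1-2xv-xv^2)^{n-i+2-\gamma}},\label{G1}\\
\Gamma_i&=[s^i]\ (1+2s)^{n_1+n_2+6\gamma-6}(1+s)^{8-8\gamma}.\label{G2}
\end{align}
\end{lem}

\begin{proof}
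In the first case we treat $\sum_cx^cK_c$ all at once, and put $Z=(1+xu)/(1-u)$. In the second case we put $Z=1+u$. Write
\[
Z=\exp\sum_{m\ge1}\frac{p_mu^m}{m},\qquad w=\frac{uZ'}{Z}=\sum_{m\ge1}p_mu^m .
\]
Our sheaf on $X^{(n)}$ corresponds to $\sum_cx^c\wedge^c$ of the permutation representation of $S_n$ in the first case, and to the sign in the second. In both cases its character at a permutation $\tau$ with cycle lengths $m_1,m_2,\dots$ is $p_\tau=\prod_ap_{m_a}$. In characteristic zero, the Lefschetz number of an automorphism of finite order is the Euler characteristic of its fixed locus. Hence
\begin{equation}\label{fix}
e_i=\sum_{(\tau_\nu)}\prod_\nu\frac{p_{\tau_\nu}}{n_\nu!}\cdot\chi\Big(\PP^i\times_{\prod|\cL_\nu|}\prod_\nu F_{\tau_\nu}\Big),
\end{equation}
where $F_\tau=\{(x_a)\in\prod_aX:\cO(\sum m_ax_a)\cong\cL\}$. It maps to the linear system $|\cL|=\PP^N$, with $N=n-\gamma$.

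As $\cL$ is generic, $F_\tau$ is smooth of codimension $\gamma$ (or empty) and has trivial normal bundle. Let $\eta_a$ be the class of a point in the $a$-th copy of $X$. The hyperplane class $H$ pulls back to $\sum m_a\eta_a$. The class of $F_\tau$ is the pullback of the class of a point of $\Pic^n$, namely
\[
\prod_{l=1}^\gamma\Big(\sum_am_a\alpha_{l,a}\Big)\Big(\sum_am_a\beta_{l,a}\Big),
\]
where $\alpha_l,\beta_l$ is a symplectic basis of $H^1(X)$. In an integral against a polynomial in the $\eta_a$, each $\alpha_{l,a}$ must be paired with $\beta_{l,a}$, so this class can be replaced by $(\sum m_a^2\eta_a)^\gamma$. Therefore
\[
\int_{F_\tau}H^jc(TF_\tau)=j!\,\gamma!\,[t_1^jt_2^\gamma]\prod_a\left(2-2\gamma+t_1m_a+t_2m_a^2\right).
\]
By the exponential formula, the sum of these integrals with weights $p_\tau/n!$ is
\[
I_j=[u^n]\,Z^{2-2\gamma}w^j(uw')^\gamma=\Res_{w=0}\Omega(w)w^j\,dw,\qquad \Omega=Z^{2-2\gamma}(uw')^{\gamma-1}u^{-n}.
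\]
Here $\Omega$ is viewed as a Laurent series in $w$, with a pole of order $N+1$. So the weighted sum of the pushforwards of the $c(TF_\tau)$ to $\PP^N$ is
\[
\sum_{j=0}^NI_jH^{N-j}\equiv H^{N+1}\Omega(H)\pmod{H^{N+1}}.
\]

By Kleiman's theorem \cite{Kle}, the fiber products in \eqref{fix} are transverse. The total Chern class of such a product is $c(T\PP^i)\prod_\nu c(TF_{\tau_\nu})/c(T\PP^{N_\nu})$. As $i\le N_\nu$, we get
\[
e_i=[H^i]\,(1+H)^{i+1}\prod_\nu G_\nu,\qquad G_\nu=\Big(\frac H{1+H}\Big)^{N_\nu+1}\Omega_\nu(H).
\]
The substitution $s=-H/(1+H)$ turns this into $e_i=(-1)^i[s^i](1+s)^{-2}\prod G_\nu$. Thus
\[
\Gamma_i=[s^i]\prod_\nu G_\nu,\qquad G_\nu=\Big(\frac{-s}u\Big)^{n_\nu}J^{\gamma-1},\qquad J=\frac{uw'}{-sZ^2},\qquad s=\frac{-w}{1+w}.
\]

In the second case $u=-s/(1+2s)$ and $J=(1+2s)^3(1+s)^{-4}$, which gives \eqref{G2}. In the first case put $v=-u$ and $R=1-2xv-xv^2$. Then
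\[
s=\frac{(1+x)v}R,\qquad J=\frac{(1+xv^2)R}{(1-xv)^4},\qquad \frac vs\frac{ds}{dv}=\frac{1+xv^2}R .
\]
Now \eqref{G1} follows from the change of variables formula $[s^i]G=[v^i]\,G\cdot(v/s)^{i+1}\,ds/dv$.
\end{proof}

Proposition \ref{betti} follows from the three lemmas, on applying Cauchy's inequality to \eqref{G1} and \eqref{G2}.

\section{Two linear forms in M\"obius}

We keep the notation of Theorem \ref{chowla} and assume that $d>\gamma$. The set $\cM_{B,D}$ is an affine space under the sections of
\[
\cN=\cL(-\infty-\lcm(B,D)).
\]
Let $V=H^0(X_k,\cN)$. Since $\dim V=d>\gamma$, Riemann--Roch gives $\deg\cN=d+\gamma-1$, and
\begin{equation}\label{jets}
V\to H^0(\cN|_E)\text{ is onto for every effective $E$ with }\deg E\le d-\gamma .
\end{equation}
Fix $f_*\in\cM_{B,D}$. To a point $(\lambda:g)$ of $\PP^d=\PP(k\oplus V)$ we attach
\[
f_1=\lambda f_*+g\in H^0(\cL(-B)),\qquad f_2=\lambda(f_*+h)+g\in H^0(\cL(-D)).
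\]
Evaluation at $\infty$ shows that both maps are injective on $k\oplus V$. We are therefore in case (2) of Proposition \ref{betti}, with $\A^d=\{\lambda\ne0\}$. Up to sign, the sum in Theorem \ref{chowla} is the sum of the trace function of $\cK$ over $\A^d(\F_q)$. Most of this section is devoted to the following statement.

\begin{thm}\label{vanish}
Let $i\ge1$ be an integer with $\kappa i\le d-\gamma-\sigma$. Then $H_c^j(\A^d,\cK)=0$ for $j>2d-i$.
\end{thm}

Call a point of $X(k)$ \emph{special} if it lies in the support of $\infty+B+D+\dv h$, and \emph{ordinary} otherwise. Put $\Phi=(\lambda f_*+g)/h$. Near an ordinary point, the divisors of $f_1$ and $f_2$ are cut out by $\Phi$ and $\Phi+\lambda$. We write $z$ for a local coordinate at the point under discussion, and $\Phi'=d\Phi/dz$.

Put $m=2i$, and fix distinct ordinary points $x_1,\dots,x_m$. Let $Y\subset\PP^d\times(\PP^2)^m$ be the closure of the graph of the map $\A^d\to(\PP^2)^m$ with components
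\[
\ev_l=(\lambda:\Phi(x_l):\Phi'(x_l)).
\]
Let $\cF$ be the extension by zero of $\cK$ from $\A^d$ to $Y$. Put $O=(1:0:0)$, and let $\iota_l\colon Z_l\to Y$ be the inclusion of the locus $\ev_l=O$.

\subsection{Multiple zeros}

Fix $\pt=(\lambda_0:g_0)\in\PP^d(k)$, and let $\Phi_0$ be the value of $\Phi$ at $(\lambda_0,g_0)$. For $x\in X(k)$, let $r_1,r_2$ be the orders of $f_1,f_2$ at $x$. We call $x$ \emph{multiple} if $\max(r_1,r_2)\ge2$. To each multiple point we attach two integers. The first, $N_x$, is the length of the jet of $g$ that we will need to control at $x$. The second, $n_x$, counts linear conditions that $\pt$ satisfies at $x$. There are three types.

\begin{itemize}
\item[(a)] \emph{The point $x$ is special.} Let $o_1,o_2$ be the orders of vanishing at $x$ of the maps $\cN\to\cL(-B)$ and $\cN\to\cL(-D)$. Put
\[
N_x=\sum_{\nu:\ r_\nu\ge2}r_\nu,\qquad n_x=\max(0,r_1-o_1,r_2-o_2).
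\]
The vanishing of $f_1$ or $f_2$ prescribes the first $n_x$ Taylor coefficients of $g$ as multiples of $\lambda$. These are the $n_x$ conditions.

\item[(b)] \emph{The point $x$ is ordinary and $\lambda_0\ne0$.} Exactly one $r_\nu$ is nonzero, and we put $N_x=n_x=r_\nu$. The conditions are the vanishing of the first $n_x$ Taylor coefficients of $f_\nu$.

\item[(c)] \emph{The point $x$ is ordinary and $\lambda_0=0$.} Here $r_1=r_2=r$, say. Put
\[
N_x=\min(2r,1+\ord_x\Phi_0'),\qquad n_x=r+\#\{t: r\le t<N_x,\ p\nmid t\}.
\]
The conditions are the vanishing of the coefficient of $z^t$ in $\Phi$, for all $t<r$ and for all $t<N_x$ prime to $p$.
\end{itemize}

\begin{lem}\label{count}
The sum of $N_x$ over the special multiple points is at most $\sigma+\frac52\sum n_x$, where the last sum is over the same points. At an ordinary multiple point we have $n_x\ge2$, and
\[
N_x\le2(n_x-1)\quad\text{if $p$ is odd},\qquad N_x\le3(n_x-1)\quad\text{if }p=2.
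\]
\end{lem}

\begin{proof}
In type (a) put $o=o_1+o_2$. This is $2$ above $\infty$ and $|\ord_xB-\ord_xD|$ elsewhere, so the values $o\ge2$ add up to at most $\sigma$. We always have $N_x\le2n_x+o$. Suppose that $o\le1$. Then either $n_x\ge2$ and $N_x\le2n_x+1$, or $n_x=1$ and $N_x=2$. In both cases $N_x\le\frac52n_x$.

At an ordinary point $N_x=n_x\ge2$, unless we are in type (c) with $p\mid r$. In that case $N_x-n_x\le r/p$. This is at most $r-2\le n_x-2$ for odd $p$, and at most $n_x/2\le 2n_x-3$ for $p=2$.
\end{proof}

\begin{lem}\label{local}
Suppose that $\sum_xN_x\le d-\gamma$, and that $\Phi_0$ vanishes to order exactly $2$ at $x_j$. Then $\iota_j^!\cF$ vanishes over a neighborhood of $\pt$.
\end{lem}

\begin{proof}
We construct a smooth map to a model in which the multiple points are separated from one another. Since $\iota_j^!$ commutes with smooth pullback, we may replace $\PP^d$ by $(k\oplus V)\setminus\{0\}$, and we may adjoin parameters. For each $x$ of type (c) we adjoin the coefficients of a polynomial $\phi_x(z)$ of degree less than $2r$, and use $w=z(1+\phi_x(z))$ as the coordinate at $x$. At the other points we put $w=z$. Let $\cO$ be the strict henselization of the enlarged space at the point $(\lambda_0,g_0)$, $\phi_x=0$.

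Over $\cO$, the component of $\dv f_\nu$ through $x$ is finite and flat of degree $r_\nu$. It is thus defined by a monic polynomial $P_{\nu,x}\in\cO[w]$ that reduces to $w^{r_\nu}$. The sheaf $\cK$ is the tensor product of the sign sheaves of those $P_{\nu,x}$ that have degree at least $2$.

\emph{Step 1: the model.} For each multiple $x$ we choose a tuple $u_x$ of elements of $\cO$ such that these polynomials are functions of $(\lambda,u_x)$. We also compute $du_x$ on tangent vectors $(\dot\lambda,\dot g,\dot\phi)$ with $\dot\lambda=0$.

In type (a), trivialize $\cN$ near $x$, and let $\Pi$ be the product of the $P_{\nu,x}$ with $r_\nu\ge2$. Let $u_x$ consist of the $N_x$ coefficients of the remainder $u(z)$ of $g-g_0$ modulo $\Pi$. Then $du_x$ is $\dot g\bmod z^{N_x}$. Replacing $g$ by $g_0+u(z)$ changes $f_\nu$ by a multiple of $\Pi$ and does not change it at the closed point. The new zero scheme at $x$ then has degree $r_\nu$ and contains the old one, so they agree. Hence $P_{\nu,x}$ is pulled back from an \'etale neighborhood in the space of $(\lambda,u_x)$.

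In type (b), let $u_x$ consist of the coefficients of $P_{\nu,x}$. Up to an isomorphism of the target, $du_x$ is again $\dot g\bmod z^{N_x}$.

In type (c), drop $x$ from the notation and write $\Phi=U_1P_1$ and $\Phi+\lambda=U_2P_2$, with $U_1,U_2$ units. Modulo $\lambda$ we have $P_2=P_1$ and $U_2=U_1$. So
\[
P_2=P_1+\lambda\eta,\qquad \eta\in\cO[w],\quad\deg\eta<r .
\]
Reducing $\Phi+\lambda=U_2P_2$ modulo $P_1$ and canceling $\lambda$ gives $U_2\eta\equiv1\pmod{P_1}$. Let $u_x$ consist of the $2r$ coefficients of $P_1$ and $\eta$. On $\lambda=0$, the pair $(P_1,\eta)$ is equivalent to the pair $(P_1,U_1\bmod P_1)$. Its first order variation is therefore equivalent to that of $\Phi$, regarded as a series in $w$, modulo $w^{2r}$. That is, up to an isomorphism of the target, $du_x$ is
\[
\dot g/h-z\Phi_0'\dot\phi_x\bmod z^{2r}.
\]
As $\dot\phi_x$ varies, the second term runs over all multiples of $z^{N_x}$.

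By \eqref{jets} and the hypothesis, the jets $\dot g\bmod z^{N_x}$ at all the multiple points can be prescribed independently. Hence the map $(\lambda,(u_x)_x)$ is smooth at our point.

\emph{Step 2: the blow-up.} Let $J_l$ be the ideal $(\Phi(x_l),\Phi'(x_l))$. Then $Y$ is the blow-up of the product of the ideals $(\lambda,J_l)$. The locus $Z_l$ lies in the chart where $\lambda$ generates $(\lambda,J_l)$, and is cut out there by $J_l/\lambda$. The ideal $J_l\cO$ is trivial unless $\Phi_0$ has a multiple zero at $x_l$. In that case it is generated by the two lowest coefficients of $P_{1,x_l}$, because $w$ vanishes at $x_l$. Thus $Y$, $Z_j$ and $\cF$ are all pulled back from the model.

In the chart of the model that contains $Z_j$ we have
\[
P_{1,x_j}=w^2+\lambda(\alpha w+\beta),\qquad Z_j=\{\alpha=\beta=0\},
\]
where $\alpha,\beta$ are coordinates. In type (c), we replace the coordinates $\eta$ at $x_j$ by $\tilde\eta=\eta+\alpha w+\beta$. Then $P_{2,x_j}=w^2+\lambda\tilde\eta$ does not involve $\alpha$ or $\beta$. The chart is now a product $\A^2_{\alpha,\beta}\times Y^\flat$, with $\lambda$ a function on $Y^\flat$. On it, $\cF$ is the sign sheaf of $P_{1,x_j}$ tensored with a sheaf from $Y^\flat$ that vanishes on $\lambda=0$.

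\emph{Step 3: vanishing.} If $p$ is odd, put $t=\lambda\alpha^2-4\beta$ and use it as a coordinate instead of $\beta$. The sign sheaf is the quadratic Kummer sheaf of $\lambda t$. Let $G=\mathbb G_m$ act by scaling $t$. If $p=2$, put $t=\lambda\alpha^2$. The sign sheaf is the Artin--Schreier sheaf of $\beta/t$. Let $G=\mathbb G_a$ act by $\beta\mapsto\beta+ct$.

In both cases $\cF$ is the extension by zero of its restriction $\cF^\circ$ along the open immersion $\jmath$ of $\{t\ne0\}$. The group $G$ fixes $\{t=0\}$ pointwise, and the action pulls $\cF^\circ$ back to $\mathcal E\boxtimes\cF^\circ$ for a nontrivial character sheaf $\mathcal E$ on $G$. Let $\mathcal C$ be the restriction of $R\jmath_*\cF^\circ$ to $\{t=0\}$. Smooth base change gives $\Ql\boxtimes\mathcal C\cong\mathcal E\boxtimes\mathcal C$, and since $H^*_c(G,\mathcal E)=0$ this forces $\mathcal C=0$. Hence $\cF=R\jmath_*\cF^\circ$. As $Z_j\subset\{t=0\}$, we conclude that $\iota_j^!\cF=0$.
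\end{proof}

\subsection{A dimension count}

For $S\subset\{1,\dots,m\}$, let $\iota_S\colon Y_S\to Y$ be the inclusion of the locus where $\ev_l=O$ precisely for $l\in S$. Suppose that $\pt$ is in the image of $Y_S$. Then $\Phi_0$ has a multiple zero at $x_l$ for every $l\in S$. Let $b(\pt)$ be the number of $l\notin S$ for which it also has a multiple zero at $x_l$. Define the \emph{excess} of $\pt$ by
\[
e(\pt)=\sum_{x\text{ special}}n_x+\sum_{l\in S}(n_{x_l}-2)+\sum_{\text{other }x}(n_x-1),
\]
where the sums run over multiple points. Finally put
\[
e_S=\min(i,\,2m-2|S|+1).
\]

\begin{lem}\label{dim}
Suppose that $|S|>i$.
\begin{enumerate}
\item The complex $\iota_S^!\cF$ vanishes over a neighborhood of every $\pt$ with $e(\pt)<e_S$.
\item For each $b$, the points with $e(\pt)\ge e_S$ and $b(\pt)=b$ lie in a closed subset of $\PP^d$ of codimension at least $2|S|+e_S+b$.
\end{enumerate}
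\end{lem}

\begin{proof}
(1) Put $e=e(\pt)$, so that $e<i$ and $2|S|+e\le4i$. By Lemma \ref{count},
\[
\sum_xN_x-\sigma\le
\begin{cases}
2|S|+\frac52e\le4i+\frac32i,&p\text{ odd},\\
3|S|+3e\le6i+\frac32i,&p=2.
\end{cases}
\]
So $\sum N_x\le\kappa i+\sigma\le d-\gamma$. Since $e<|S|$, some $j\in S$ has $n_{x_j}=2$. Lemma \ref{local} applies to this $j$, and $Y_S\subset Z_j$.

(2) We select some of the conditions satisfied by $\pt$. Begin with the first two at each of the $|S|+b$ points $x_l$ where $\Phi_0$ has a multiple zero. This selection has excess $b$. We can raise the excess by one in two ways: by adding the next condition at a special point or at a point already in use, or by adding the first two conditions at a new ordinary point. Either step increases the total length of the jets involved by at most $2$. Stop as soon as the excess is at least $e_S$. The total length is then at most
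\[
\max(2m,\,2|S|+2e_S)\le5i+1\le d-\gamma,
\]
so the selected linear conditions are independent by \eqref{jets}. If $t$ new ordinary points were used, there are at least $2|S|+e_S+b+t$ conditions. Letting these $t$ points move on $X$ lowers the codimension by at most $t$. Apart from their positions, there are only finitely many possible selections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Restrict everything to the preimage of a generic linear subspace $\PP^{2m}\subset\PP^d$. The universal subspace is smooth over $\PP^d$, so this restriction commutes with the functors $\iota_S^!$. By Lemma \ref{lef}, it suffices to show that $H_c^j(\A^{2m},\cK)=0$ for $j>4m-i$.

By \eqref{jets}, the map $\ev=(\ev_l)$ is an affine-linear surjection $\A^d\to(\A^2)^m$. It therefore identifies our generic $\A^{2m}$ with $(\A^2)^m$. Hence $\cG=R\ev_*\cF$ is the extension by zero of $\cK$ from $\A^{2m}$ to $(\PP^2)^m$, and it lies in $\pD^{\le2m}$. Stratify $(\PP^2)^m$ by the sets
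\[
Q_S=\{O\}^S\times(\PP^2\setminus\{O\})^{S^c},
\]
and let $\cG_S$ be the $!$-restriction of $\cG$ to $Q_S$. By the long exact sequences of cohomology with supports, it is enough to prove that $H^j(Q_S,\cG_S)=0$ for all $S$ and all $j>4m-i$.

Projection from $O$ in each factor outside $S$ is an affine morphism $\rho\colon Q_S\to(\PP^1)^{m-|S|}$. By (P3) and (P1), the complex $R\rho_*\cG_S$ lies in $\pD^{\le2m+2|S|}$. Let $d_S$ be the dimension of its support. By (P4), it suffices to show that the complex is zero or that
\begin{equation}\label{goal}
2|S|+d_S\le2m-i .
\end{equation}
If $|S|\le i$, this follows from $d_S\le m-|S|$ and $m=2i$.

Suppose that $|S|>i$. By base change, $\cG_S=R\ev_*\iota_S^!\cF$. By Lemma \ref{dim}, the points $\pt\in\PP^{2m}$ that lie under the support of $\iota_S^!\cF$ and have $b(\pt)=b$ form a set of dimension at most $2m-2|S|-e_S-b$. The point $\pt$ determines $\ev_l$ unless $\Phi_0$ has a multiple zero at $x_l$. So the fiber of $Y_S$ over $\pt$ has an image of dimension at most $b$ under $\rho\circ\ev$. If $e_S=2m-2|S|+1$, it follows that the support is empty. Otherwise $e_S=i$ and $d_S\le2m-2|S|-i$, which is \eqref{goal}.
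\end{proof}

\begin{proof}[Proof of Theorem \ref{chowla}]
Let $i=\lfloor(d-\gamma-\sigma)/\kappa\rfloor$. If $i\le0$, the trivial bound $q^d$ suffices. Otherwise the trace formula, Deligne's bound and Theorem \ref{vanish} show that the sum has absolute value at most $\sum_{j\ge i}b_jq^{d-j/2}$. By Proposition \ref{betti}(2), this is
\[
\ll q^d(1+2s)^{2n-\deg B-\deg D}\sum_{j\ge i}(s\sqrt q)^{-j},
\]
and the theorem follows because $s\sqrt q>1$.
\end{proof}

\section{Level of distribution}

Here we prove Theorem \ref{level}. We may assume that $0\le c\le n$. Let $\mathbb T$ be the variety of nowhere vanishing sections of $\cL|_M$, which is geometrically $\mathbb G_m^m$. For $t\in\mathbb T$, the points $(\lambda:f)$ with $f\in H^0(\cL)$ and $f|_M=\lambda t$ form a projective space $\PP^d_t$ of dimension
\[
d=n-m+1-\gamma .
\]
On it $f$ is never zero, so we are in case (1) of Proposition \ref{betti}, with $\A^d_t=\{\lambda\ne0\}$. Let $\mathcal R^j$ be the $j$-th direct image with compact supports of $\cK$ to $\mathbb T$. Its stalk at $t$ is $H^j_c(\A_t^d,\cK)$. For a power $Q$ of $q$ and $t\in\mathbb T(\F_Q)$, let $S(t)$ be the sum in Theorem \ref{level}, formed over $\F_Q$.

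\begin{lem}\label{lisse}
The sheaf $\mathcal R^j$ is lisse for $j>d+4\gamma+1$.
\end{lem}

\begin{proof}
Let $\overline W\to\mathbb T$ be the proper family of points $(\lambda:f)\in\PP_t^d$ together with an ordering $\alpha_1,\dots,\alpha_n$ of the zeros of $f$. Let $\mathcal E$ be the extension by zero to $\overline W$ of the constant sheaf on $\{\lambda\neq0\}$. Then $\mathcal R^j$ is a summand of the $j$-th direct image of $\mathcal E$.

Let $\Sigma\subset\overline W$ be the closed set where $f$ has at most $m+2\gamma-2$ distinct zeros. On the hyperplane $\lambda=0$, all $m$ points of $M$ are zeros, so at most $2\gamma-2$ zeros can move there. Hence the fibers of $\Sigma\to\mathbb T$ have dimension at most $2\gamma$. We claim that $\mathcal E$ is locally acyclic over $\mathbb T$ away from $\Sigma$.

Where $\lambda\ne0$, our family is a pullback of the Abel--Jacobi map $(X\setminus M)^n\to\Pic_M$ to the generalized Picard scheme. This map is smooth unless some nonzero differential with at most simple poles along $M$ vanishes at every $\alpha_a$. Such a differential has only $m+2\gamma-2$ zeros as a section of $\Omega^1(M)$, so the map is smooth away from $\Sigma$.

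Now take a point outside $\Sigma$ with $\lambda=0$, and let $F=\{\alpha\in X^n:\cO(\sum\alpha_a)\cong\cL\}$. At least $2\gamma-1$ distinct $\alpha_a$ lie outside $M$, and moving these alone makes $X^n\to\Pic^n$ submersive. So $F$ is smooth at our point, and the local coordinates $z_a$ of the $\alpha_a$ that lie in $M$ are part of a coordinate system on $F$. Locally, $\overline W$ is defined in $\mathbb T\times\A^1_\lambda\times F$ by one equation
\[
\varepsilon_P\prod_{a:\ \alpha_a=P}z_a=\lambda
\]
for each $P\in M(k)$. Here $\varepsilon_P$ is a unit on $\mathbb T\times F$, and the product, taken over the indices with $\alpha_a=P$ at our point, is nonempty. Absorbing each $\varepsilon_P$ into one of its $z_a$ is an \'etale change of coordinates over $\mathbb T$. After it, the equations do not involve $\mathbb T$. Thus $(\overline W,\mathcal E)$ is \'etale locally a product with $\mathbb T$, which proves the claim.

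Along any trait in $\mathbb T$, the vanishing cycles of $\mathcal E$ are therefore supported in dimension at most $2\gamma$. They lie in degrees at most $d$, so their cohomology vanishes above degree $d+4\gamma$. All specialization maps of $\mathcal R^j$ are then isomorphisms for $j>d+4\gamma+1$.
\end{proof}

Put $w_0=\max(d,2d-c)+4\gamma+1$.

\begin{lem}\label{var}
As $Q\to\infty$ with all other data fixed, the mean of $|S(t)|^2$ over $\mathbb T(\F_Q)$ is $O(Q^{w_0})$.
\end{lem}

\begin{proof}
The number $S(t)$ is the sum of $\mu_c$ over the effective divisors prime to $M$ in the class of $(\cL,t)$ in $\Pic_M^n(\F_Q)$. There are $\asymp Q^{m-1+\gamma}$ classes, and each arises from fewer than $Q$ of the $\asymp Q^m$ values of $t$. For a unitary character $\chi$ of $\Pic_M(\F_Q)$, the sum of $\mu_c\chi$ over the effective divisors of degree $n$ prime to $M$ is
\[
[u^c]L(u,\chi)^{-1}\cdot[u^{n-c}]L(u,\chi).
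\]
By Weil's Riemann hypothesis, this is $O(Q^{n/2})$ if $\chi$ is nontrivial on $\Pic^0_M(\F_Q)$, and $O(Q^{(c+1)/2+n-c})$ for trivial $\chi$. Parseval's identity now bounds the mean by $O(Q^{d+\gamma}+Q^{2d-c+\gamma+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Up to sign, $S(t)$ is the alternating sum of the trace functions of the $\mathcal R^j$, and $\mathcal R^j$ is mixed of weights at most $j$. For $j>w_0$ it is lisse by Lemma \ref{lisse}, so its irreducible constituents are pure. The contribution of all weights above $w_0$ is thus the trace function $S_1$ of a combination $\sum a_\nu\cG_\nu$, where the $a_\nu$ are nonzero integers and the $\cG_\nu$ are pairwise nonisomorphic irreducible pure lisse sheaves on $\mathbb T$. By Lemma \ref{var}, the mean of $|S_1|^2$ over $\mathbb T(\F_Q)$ is $O(Q^{w_0})$.

Suppose that the combination is nonempty, and let $w>w_0$ be the largest weight in it. Take $Q=q^r$. By Deligne's bound, the mean of $Q^{-w}|S_1|^2$ is
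\[
\sum_{\nu,\nu'}a_\nu a_{\nu'}\operatorname{tr}\left(\mathrm{Frob}_q^r,\ (\cG_\nu\otimes\cG_{\nu'}^\vee)_{\pi_1(\mathbb T_k)}\right)+o(1),
\]
where the sum is over the sheaves of weight $w$. Frobenius acts on these coinvariants semisimply, with eigenvalues of absolute value $1$. By Schur's lemma, the eigenvalue $1$ occurs only when $\nu=\nu'$, and then exactly once. So the Ces\`aro mean over $r$ tends to $\sum a_\nu^2>0$, which is a contradiction.

Hence $S_1=0$, and $|S(t)|\le q^{w_0/2}\sum_{i\le d}b_i$ for $t\in\mathbb T(\F_q)$. As $vy<1$, Proposition \ref{betti}(1) gives $\sum_{i\le d}b_i\ll x^{-c}y^mv^{m-n}$.
\end{proof}

\section{Twins}

In this section, implied constants and $o(n)$ terms may depend on $X$ and $\infty$, but not on $\cL,h,\xi$. An effective divisor of degree at most $n$ contains $o(n)$ distinct primes and has $q^{o(n)}$ effective subdivisors. By Rankin's trick, there are $q^{o(n)}$ effective divisors of degree at most $n$ supported on the zeros of $h$. From $\Lambda=-\sum_cc\,\mu_c$ we get
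\begin{equation}\label{decomp}
\sum_{f\in\cM}\Lambda(f)\Lambda(f+h)=\sum_{a,c\le n}ac\,S_{a,c},\qquad S_{a,c}=\sum_{f\in\cM}\mu_a(f)\mu_c(f+h).
\end{equation}

\subsection{Singular series}

\begin{prop}\label{sing}
We have
\[
\sum_{a,c\le2n/5}ac\,S_{a,c}=\mathfrak S(h)|\cM|+O\left(q^{9n/10+o(n)}\right).
\]
\end{prop}

\begin{proof}
Let $n$ be large, and let $A,C$ be reduced divisors of degree at most $2n/5$. By Riemann--Roch, the number of $f\in\cM$ with $A\mid f$ and $C\mid f+h$ is $|\cM|/|\lcm(A,C)|$ if $A$ and $C$ are prime to $\infty$ and $\gcd(A,C)\mid h$. Otherwise it is zero. So in our range $S_{a,c}=|\cM|\cdot[u_1^au_2^c]H$, where
\[
H=\prod_{P\ne\infty}\left(1-\frac{u_1^{\deg P}+u_2^{\deg P}-\mathbf 1_{P\mid h}(u_1u_2)^{\deg P}}{|P|}\right).
\]
Write $H=G/(Z_X(u_1/q)Z_X(u_2/q))$. On the polydisc $|u_1|,|u_2|\le q^{1/4}$, the Euler factor of $G$ at $P$ is $1+O(|P|^{-1/2})$ if $P\mid h$ or $P=\infty$, and $1+O(|P|^{-3/2})$ otherwise. By the Riemann hypothesis, $1/Z_X(u/q)$ is holomorphic for $|u|<q^{1/2}$. Hence $H$ is holomorphic and bounded by $q^{o(n)}$ on the polydisc, and $[u_1^au_2^c]H\ll q^{o(n)-(a+c)/4}$.

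We may therefore extend the sum over $a,c$ to infinity, at the cost of the stated error. The completed sum is $|\cM|$ times
\[
\frac{\partial^2H}{\partial u_1\partial u_2}(1,1)=c_X^{-2}G(1,1)=\mathfrak S(h).\qedhere
\]
\end{proof}

\subsection{The remaining ranges}

\begin{prop}\label{mid}
For a fixed admissible pair $(x,v)$ we have
\[
S_{a,c}\ll q^{n+o(n)}x^{-c}y^av^{a-n}\left(q^{-(n-a)/2}+q^{-c/2}\right)+q^{a+o(n)}.
\]
\end{prop}

\begin{proof}
We have $S_{a,c}=\sum_A\mu(A)\sum_{f\in\cM,\ A\mid f}\mu_c(f+h)$, where $A$ runs over the reduced divisors of degree $a$ prime to $\infty$. Put $G=\gcd(A,\dv h)$ and $M=\infty+A-G$. In the inner sum, $f+h$ runs over the sections of $\cL(-G)$ with a prescribed nowhere vanishing restriction to $M$. For any effective $E$ we have
\[
\mu_c(G+E)=\sum_{G_1\le G}\mu(G_1)\sum_{\substack{G_2\le E\\ \operatorname{supp}G_2\subset\operatorname{supp}G}}\mu_{c-\deg G_1-\deg G_2}(E-G_2),
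\]
as one checks prime by prime from $\sum_c\mu_c(E)u^c=\prod_{P\le E}(1-u^{\deg P})$.

There are $q^{o(n)}$ triples $(G,G_1,G_2)$. Fix one, with degrees $g,g_1,g_2$. For each of the $O(q^{a-g})$ choices of $A$, we are left with a sum as in Theorem \ref{level} for the line bundle $\cL(-G-G_2)$, with parameters
\[
n'=n-g-g_2,\qquad m'=a-g+\deg\infty,\qquad c'=c-g_1-g_2 .
\]
If $m'>n'-2\gamma$, this sum has $O(1)$ terms and is at most $q^{o(n)}$. Otherwise we apply the theorem. Using $g_1\le g$, $\max(1,x)\le y$ and $xv\le1$, we obtain the bound
\[
\ll x^{-c}y^av^{a-n}\left(q^{(n-a)/2}+q^{n-a-c/2+g/2}\right).
\]
Summing over $A$ and over the triples completes the proof.
\end{proof}

\begin{prop}\label{top}
For fixed $s$ with $q^{-1/2}<s<1/2$ we have
\[
S_{a,c}\ll q^{n+o(n)}(1+2s)^{a+c}(s\sqrt q)^{-(a+c-n)/\kappa}.
\]
\end{prop}

\begin{proof}
Passing to complementary divisors, we see that $S_{a,c}$ is the total of the sums in Theorem \ref{chowla} over $\deg B=n-a$ and $\deg D=n-c$. Whenever $\cM_{B,D}$ is nonempty, we have $d\ge a+c-n-O(1)$. Also $(s\sqrt q)^{1/\kappa}\le q^{1/11}$. So it suffices to observe that
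\[
\sum_{B,D}|\cM_{B,D}|\,|B^\sharp|^{\frac1{11}}|D^\sharp|^{\frac1{11}}\le q^{o(n)}\sum_{f\in\cM}|(\dv f)^\sharp|^{\frac1{11}}\,|(\dv(f+h))^\sharp|^{\frac1{11}}\ll q^{n+o(n)}.
\]
For the last step we use Cauchy--Schwarz, the bound $q^{n+1}/|E|$ for the number of nonzero sections divisible by $E$, and the convergence of $\sum_{E=E^\sharp}|E|^{-9/11}$.
\end{proof}

\subsection{The Hardy--Littlewood formula}

\begin{proof}[Proof of Theorem \ref{main}]
For a parameter $1/2<\theta<1$, put
\[
L=16\left(\frac{192}{95}\right)^{\theta/(1-\theta)},\qquad r=\frac{2\theta\kappa}{2\theta-1},\qquad C=\frac{2r^r}{(r-1)^{r-1}},
\]
and suppose that $\max(L,C)<\sqrt q$. We bound the terms of \eqref{decomp} not covered by Proposition \ref{sing}. Our hypotheses are symmetric in $f$ and $f+h$, so we may assume that $a\le c$ and $c>2n/5$.

Suppose first that $a\le\theta n$ and $c\ge n-a$. Apply Proposition \ref{mid} with $(x,v)=(2,1/16)$, for which $y=384/95$. Since $c\ge a$, we get
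\[
S_{a,c}\ll q^{n+o(n)}\left(\frac{192}{95}\right)^a\left(\frac{16}{\sqrt q}\right)^{n-a}\le q^{n+o(n)}\left(\frac L{\sqrt q}\right)^{(1-\theta)n}.
\]

Next suppose that $c<n-a$, so that $a<n/2$. Apply Proposition \ref{mid} with $(x,v)=(1,1/5)$, for which $y=25/7<5$. This gives
\[
S_{a,c}\ll q^{n+o(n)}\left(5q^{-1/5}\right)^n .
\]

In the remaining case $a>\theta n$. Then $a+c>2\theta n$, which implies that $a+c\le r(a+c-n)/\kappa$. Take $s=1/(2r-2)$, so that $(1+2s)^r/s=C$ and $q^{-1/2}<s<1/2$. Proposition \ref{top} gives
\[
S_{a,c}\ll q^{n+o(n)}\left(\frac C{\sqrt q}\right)^{(a+c-n)/\kappa}\le q^{n+o(n)}\left(\frac C{\sqrt q}\right)^{(2\theta-1)n/\kappa}.
\]

Altogether, the sum \eqref{decomp} equals $\mathfrak S(h)|\cM|+O(q^{n+o(n)}\Delta^n)$, where
\[
\Delta=\max\left\{q^{-1/10},\ 5q^{-1/5},\ \left(\frac L{\sqrt q}\right)^{1-\theta},\ \left(\frac C{\sqrt q}\right)^{(2\theta-1)/\kappa}\right\}.
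\]
We choose $\theta$ as follows, noting that an even $q>10^4$ is at least $2^{14}$.
\[
\begin{array}{c|c|c|c|c|c|c}
q&\kappa&\theta&r&L&C&\sqrt q\\ \hline
\text{odd}&11/2&18/25&18&<97.8&<95.2&>100\\
\text{even}&15/2&8/11&24&<104.6&<127.8&\ge128
\end{array}
\]
Since also $q^{1/5}>6$, we have $\Delta\le q^{-2\delta}$ for an absolute constant $\delta>0$. For odd $q>10^{103}$ we take $\theta=13/15$ instead. Then $r=13$, $C<L<1551$, and both exponents in $\Delta$ equal $2/15$. As $1551^{32}<10^{103}$, we get $\Delta<q^{-1/16}$.

Finally, a section with a prescribed nonzero value at $\infty$ is determined by its divisor. So proper prime powers contribute $O(n^2q^{n/2})$ to \eqref{decomp}, while every prime pair contributes $n^2$. Dividing by $n^2$ gives the theorem.
\end{proof}

\end{document}
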